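\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Mather's $\beta$-function does not determine a convex billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct non-isometric strictly convex billiard tables with the same Mather $\beta$-function, that is, with the same maximal marked length spectrum. For every $\alpha<1$ there are such pairs of class $C^{2,\alpha}$, with positive curvature, arbitrarily $C^{2,\alpha}$-close to a disk. For every finite $r$ there are such pairs of class $C^r$ whose curvature vanishes at exactly one point.
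\end{abstract}

\maketitle

\section{Introduction}

A \emph{Birkhoff billiard} is the motion of a free particle in a bounded strictly convex planar domain $\Omega$, with mirror reflection at the boundary. For each rational $p/q\in(0,\frac12]$, a longest inscribed $q$-gon winding $p$ times is a periodic orbit. Its perimeter $L_\Omega(p/q)$, as a function of $p/q$, is the (maximal) \emph{marked length spectrum}. The same information is carried by \emph{Mather's $\beta$-function}, the continuous function with $\beta_\Omega(p/q)=-L_\Omega(p/q)/q$.

Baranzini, Bialy and Sorrentino \cite{BBS} showed that, among $C^2$ tables of positive curvature, a disk is recognized from its perimeter and one value of $\beta$. The question behind their work is whether the whole function $\beta_\Omega$ determines an arbitrary table up to isometry. We show that in their class it does not.

\medskip
\noindent\emph{Arbitrarily close to the disk there are two non-isometric $C^{2,\alpha}$ tables of positive curvature whose $\beta$-functions agree at every rotation number.}
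\medskip

If one flat point is allowed, no finite amount of smoothness restores rigidity.

\medskip
\noindent\emph{For every $r<\infty$ there are two non-isometric strictly convex $C^r$ tables with the same $\beta$-function.}
\medskip

The precise statements are in {\bf Theorem \ref{main}}. We do not settle the case of $C^\infty$ tables.

The idea is as follows. We start from a symmetric table with one singular point that pins the maximal polygons. Their vertices then form very thin sets, and a small bump placed in a gap is hidden from all maximal polygons with long sides. Polygons with very short sides feel the bump only through a delay. So each bump matters in a limited range of rotation numbers. We build two tables that look like mirror images in some ranges and look identical in the others. Their $\beta$-functions nearly agree, and the errors are removed exactly by much narrower bumps.

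The main difficulty is that a correcting bump creates new errors at smaller rotation numbers. We therefore put a displaced copy of it in the other table. The polygons being corrected miss the copy. Polygons with much shorter sides are delayed by just that displacement, and meet the copy in the same way as the original.

\subsection{Comparison with previous literature}
The question is stated for smooth tables in \cite{KS}, and is recorded as open in \cite{Fi}. Positive results include deformational rigidity of symmetric tables near the disk \cite{DKW}, generic recovery of Lyapunov exponents \cite{HKS}, and compactness of smooth isospectral sets \cite{Vig}.

The closest negative result is due to Buhovsky and Kaloshin \cite{BK}. They found non-isometric $C^\infty$ tables with the same Marvizi--Melrose invariants \cite{MM}, that is, the same Taylor series of $\beta$ at $0$, and with a sequence of periodic orbits of equal lengths. We use two of their ideas: permuting arcs, and perturbing in the gaps left by orbits already treated. Reflecting a hidden bump is the idea of the non-convex Penrose--Lifshits examples \cite{FK}. Our delays are local forms of the invariants of \cite{La,MM}, whose leading terms are studied in \cite{Vig}. Pinning is an instance of the anti-integrable limit \cite{AA}. That flat points and curvature singularities destroy invariant curves goes back to \cite{Ma,Hu}.

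\subsection{Organization of the article}
\begin{itemize}
\item Section \ref{sec:AM} defines pinned tables and describes their minimizers.
\item Section \ref{sec:local} treats local modifications of a table.
\item Section \ref{sec:main} states the main results and constructs isospectral pairs near any pinned table.
\item Section \ref{sec:ex} gives the two pinned tables we need, and some open questions.
\end{itemize}

\section{Aubry--Mather theory for pinned tables}\label{sec:AM}

We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ when $X/Y\in[1/C,C]$.

\subsection{The generating function}
Let $h$ be the support function and $R=h+h''$ the radius of curvature. We allow an integrable singularity of $R$ at $2\pi\Z$. An orbit is recorded by the increasing sequence $\phi_i$ of normal directions of its chords. We call $2a_i=\phi_{i+1}-\phi_i$ its \emph{steps} and $x_i=\phi_i+a_i$ its \emph{vertices}. As in \cite{BBS}, we use the generating function $\mathcal S(\phi_i,\phi_{i+1})=-2h(x_i)\sin a_i$ of Bialy and Mironov. Integration by parts gives an equivalent one that depends only on $R$:
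\begin{equation}\label{S}
S(\phi,\phi'):=\mathcal S(\phi,\phi')+\int_\phi^{\phi'}h=\int_\phi^{\phi'}\big(1-\cos\dist(\theta,\{\phi,\phi'\})\big)R(\theta)\,d\theta .
\end{equation}
The orbit equation is
\begin{equation}\label{orbit}
p_i:=\int_0^{a_i}R(\phi_i+u)\sin u\,du=\int_0^{a_{i-1}}R(\phi_i-u)\sin u\,du .
\end{equation}
The second variation is $\sum b_i(\zeta_{i+1}-\zeta_i)^2+\sum P_i\zeta_i^2$, where $b_i=\frac12R(x_i)\sin a_i$ and
\begin{equation}\label{hess}
P_i=\int_{x_{i-1}}^{x_i}\cos(\theta-\phi_i)R(\theta)\,d\theta-2b_{i-1}-2b_i .
\end{equation}
We call $[x_{i-1},x_i)$ the \emph{cell} of $\phi_i$.

A \emph{minimizer} is a periodic configuration of rotation number $\rho\le\frac12$ with least average $\mathcal S$-action. This average is $\beta(\rho)$. We call $1/\rho$ its \emph{level}. Minimizers are the maximal polygons. They minimize under compactly supported variations and do not cross their translates \cite{MF}.

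Let $i_k$ be the index of the cell containing $2\pi k$. Put $y_k=\phi_{i_k}-2\pi k$ and $m_k=i_{k+1}-i_k$. By the ordering property,
\[
m_k=\lfloor c+(k+1)/\rho\rfloor-\lfloor c+k/\rho\rfloor
\]
for some $c$. We call these periodic sequences \emph{words}, and the $m_k$ \emph{letters}. The word of a given level is unique up to shift, and its reversal is a shift of it. We use two standard facts, see \cite{Lo}.
\begin{itemize}
\item[(W1)] The words on two given letters have $O(l^3)$ subwords of length $l$.
\item[(W2)] Let $F$ depend on $l$ consecutive letters, $|F|\le1$. Along a given word, any sum of $F$ over $k$ consecutive shifts is within $l(l+1)$ of $k$ times its mean.
\end{itemize}
For (W2), note that $F$ is a step function of $c$ with jumps at $-i/\rho$, $0\le i\le l$. The indicator of an interval between two such points is its length plus a difference of fractional parts $\{c+i/\rho\}-\{c+i'/\rho\}$, whose sums telescope.

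\subsection{Pinned tables}
Let $h_0$ be an even support function, smooth with $R>0$ off $2\pi\Z$, and with $|h_0^{(k)}(x)|\le C_k|x|^{-k}$ for $0<|x|\le\pi$. Suppose that $R$ equals a constant $R_Z$ on an interval $Z\subset(0,\pi)$. We call $h=h_0+v$ \emph{admissible} if $v$ is supported in $Z\cup-Z$ and $\|v\|_{C^{10}}$ is below a fixed small threshold.

\begin{definition}
The table $h_0$ is \emph{pinned} if there are an integer $q_0$, numbers $\sigma_q>0$ with $\sigma_{q+1}/\sigma_q\in[\frac12,2]$, and intervals $J_q$, such that every admissible table has the following properties.

\smallskip\noindent{\bf (P1)} For $q\ge q_0$ and $|y|,|y'|\le\sigma_q$, exactly one orbit segment $\phi_0=y,\dots,\phi_q=2\pi+y'$ has its first and last steps in $J_q$. These steps are at distance at least $\sigma_q$ from the ends of $J_q$, and the segment is nondegenerate. We call it a \emph{transit}, and denote its $\mathcal S$-action by $H_q(y,y')$. For $|m-m'|\le1$,
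\[
\partial_2^2H_m(y,y')+\partial_1^2H_{m'}(y',y'')>2|\partial_{12}H_m(y,y')|+2|\partial_{12}H_{m'}(y',y'')| .
\]

\noindent{\bf (P2)} Minimizers of level $\le q_0$ have no vertex in $\pm Z$. Minimizers of level $\ge q_0$ are cut by the indices $i_k$ into transits, with $|y_k|\le\sigma_q/4$ for each of their letters $q$.

\smallskip\noindent{\bf (P3)} There are $C_0,c_0,D>0$ such that the following holds for large $q$ and $m,m'\in\{q-1,q,q+1\}$. Derivatives are taken in $y/\sigma_q$ and $y'/\sigma_q$, and the implied constants are $C_0$.
\begin{itemize}
\item[(a)] $-\partial_{12}H_m\asymp q^{-4}$, and the left side in (P1) is $\asymp\lambda q^{-4}$, where $\lambda=\lambda_q\ge q^{c_0}$.
\item[(b)] $|\partial_iH_m-\partial_iH_{m'}|\asymp q^{-4}$ for $m\ne m'$ and $i=1,2$.
\item[(c)] A vertex $\xi(y,y')\in Z$ of a transit has $\partial_1\xi\asymp1/q$ and $\partial_2\xi\asymp D/q$.
\item[(d)] From $Z$ to $2\pi-Z$ the steps are $\asymp1/q$. On a part of $Z$ where $v=0$, the step $\Delta_m(y,y')$ satisfies $\Delta_m-\Delta_{m+1}\asymp q^{-2}$ and $|\nabla\Delta_m|\lesssim1/(Dq^2)$.
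\item[(e)] The number $\sigma_q$, the steps, and the distances of the vertices to $2\pi\Z$ are at least $q^{-2}$. The inverse Hessian with fixed ends has norm at most $q^{10}$.
\end{itemize}
We require $D$ to be small in terms of $C_0$ and $c_0$, as needed in Lemma \ref{sep}.
\end{definition}

Fix a pinned table. By (P1), for each word the function $\sum H_{m_k}(y_k,y_{k+1})$ is strictly convex, so the minimizer is its only stationary sequence. In particular, \emph{an admissible change of $h$ that vanishes near the vertices of a minimizer changes neither that minimizer nor its action.}

By (e), the third derivatives of $H_q$ are at most $q^C$. Here and below, exponents denoted by $C$ are absolute. The implicit function theorem also gives \emph{shadowing}: a segment with first and last steps well inside $J_q$, which solves \eqref{orbit} up to $\delta\le q^{-C}$, is within $q^C\delta$ of a transit, in position and in action. By the diagonal dominance in (P1), the same holds for periodic configurations and minimizers, in the supremum norm.

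\subsection{The geometry of minimizers}

\begin{lemma}\label{thin}
Let $Q$ be large and $\delta\le1/Q$. For each letter $q\le Q$, the transits occurring in minimizers fall into $O(|\log\delta|^3)$ classes of diameter $\le\delta$. Hence the vertices in $\pm Z$ of all minimizers of level $\le Q$ are covered by $O(Q^2|\log\delta|^3)$ intervals of length $\delta$.
\end{lemma}

\begin{proof}
If two words agree on $[-l,l]$, the difference $u$ of their stationary sequences satisfies $|u_k|\le\frac12\max|u_{k\pm1}|$ for $|k|<l$, by (P1). Take $l\asymp|\log\delta|$ and use (W1).
\end{proof}

Let $q$ be large, and let $G_{q-1},G_q,G_{q+1}$ be within $q^{-20}$ of $H_{q-1},H_q,H_{q+1}$ in $C^3$. Every word in these letters has a unique $G$-stationary sequence. From now on we use the coordinate $z=(y,y')/(q\sigma_q)$ on the domain of $H_q$. Let $\Lambda_q(G)$ be the set of points $z$ given by $(y_0,y_1)$, over all words with $m_0=q$.

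\begin{lemma}\label{sep}
The set $\Lambda_q(G)$ has diameter $O(1/(q\lambda))$. Moreover:
\begin{itemize}
\item[(i)] $|\xi(z)-\xi(z')|\asymp|z-z'|$ on $\Lambda_q(G)$, for each vertex $\xi$ in $Z$ (with constants depending on $D$);
\item[(ii)] for every $\delta>0$, any chain in $\Lambda_q(G)$ with jumps $\le\delta$ has diameter $O(\delta)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u$ be the difference of the stationary sequences of two words $m\neq m'$, divided by $\sigma_q$. Then
\[
A_iu_i-B_{i-1}u_{i-1}-B_iu_{i+1}=F_i,\qquad A_i\asymp\lambda,\quad B_i\asymp1,\quad |F_i|\lesssim1,
\]
where $A_i,B_i$ are averages of second derivatives of $q^4G$. Thus $|u_i|\lesssim1/\lambda$, which gives the diameter.

Let $[-k,k']\ni0$ be the maximal interval on which the words agree. Then $F_i=0$ for $-k<i\le k'$. By (b), $|F_{-k}|\asymp|F_{k'+1}|\asymp1$, so $|u_{-k}|\asymp|u_{k'+1}|\asymp1/\lambda$. Between these sites write $u=u^L+u^R$, where both terms solve the homogeneous equation, $u^L_{k'+1}=0$ and $u^R_{-k}=0$.

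Consider the equation linearized along the sequence of $m$. The ratios of consecutive terms of its solution decaying to the right satisfy $\theta_i=B_i/(A_{i+1}-B_{i+1}\theta_{i+1})\asymp1/\lambda$. If two words agree on $[-l,l]$, their values of $\log\theta_0$ differ by at most $\min(C,q^C(C/\lambda)^{l/2})$. Expand $\log\theta_0$ as a telescoping sum of functions of $2l+1$ letters, and apply (W2) and $\lambda\ge q^{c_0}$. We find $\theta=\theta(m)\asymp1/\lambda$ such that \emph{every} product of $l$ consecutive $\theta_i$ is $\asymp\theta^l$. The same holds for decay to the left, since the Green function is symmetric with diagonal entries $\asymp1/\lambda$.

At distance $l$ from the ends of $[-k,k']$, the averaged and the linearized coefficients differ by a relative amount at most $\min(C,q^C(C/\lambda)^l)$. This changes the products by a bounded factor. Therefore
\[
|u_0^L|\asymp\theta^k/\lambda,\quad |u_1^L|\lesssim|u_0^L|/\lambda,\qquad
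|u_1^R|\asymp\theta^{k'}/\lambda,\quad|u_0^R|\lesssim|u_1^R|/\lambda ,
\]
with constants depending only on $C_0$ and $c_0$. If $k\le k'$, then $|u_1|\lesssim|u_0|$. If $k>k'$, then $|u_0|\lesssim|u_1|/\lambda$. By (c), $q(\xi(z)-\xi(z'))=\gamma_0u_0+\gamma_1u_1$ with $\gamma_0\asymp1$ and $\gamma_1\asymp D$. Since $D$ is small and $\lambda D\to\infty$, one of the two terms dominates in each case. This proves (i).

We have also shown that $|z-z'|\asymp\theta^{\min(k,k')}/(q\lambda)$. Given $z$ with word $m$, take the least $l$ with $\theta^l/(q\lambda)\le C'\delta$. The words agreeing with $m$ on $[-l,l]$ have comparable values of $\theta^l$, and give a set of diameter $O(\delta)$. For large $C'$, no jump of size $\delta$ leaves this set. This proves (ii).
\end{proof}

\section{Local modifications of the table}\label{sec:local}

Fix a large integer $n$ and put $K=4n$. Multiplicative constants may now depend on $h_0$ and $n$. Derivatives of top order are understood in $L^\infty$.

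\subsection{Crossing a piece}
A \emph{piece} is an interval of length $\ell$ on which $R\gtrsim1$ and $|R^{(k)}|\lesssim\ell^{-k}$ for $k\le K-2$, with $R=R_Z$ on an initial and a final part of length $\asymp\ell$. Let $S_0(\Delta)=R_Z(\Delta-2\sin\frac\Delta2)$ be the $S$-action of a step $\Delta$ where $R=R_Z$.

\begin{lemma}\label{cross}
Each piece has a \emph{delay} $T(\Delta)=\ell\sum_{j<n}T_j(\Delta/\ell)^{2j}$, with bounded $T_j$, with the following property. Let $\phi_0,\dots,\phi_m$ be an orbit whose first step $\Delta$ lies in the initial part and whose last step lies in the final part. Up to errors $O((\Delta/\ell)^n)$, the last step equals $\Delta$, and
\begin{equation}\label{delay}
\phi_m-\phi_0=m\Delta+T(\Delta),\qquad \sum S(\phi_i,\phi_{i+1})=mS_0(\Delta)+\int_0^\Delta S_0'T' .
\end{equation}
The same $T$ serves for translates and mirror images of the piece.
\end{lemma}

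\begin{proof}
Put the origin at the left end and let $\delta=\Delta/\ell$. We seek $U$ such that $\phi_i=\ell U(\tau+i\delta)$ is an orbit for all $\tau$. After division by $\ell^2\delta^3$, equation \eqref{orbit} is even in $\delta$ and smooth in $\ell\ge0$. At $\delta=0$ it reduces to $(R(\ell U)U'^3)'=0$. So it has a unique formal solution $\sum U_j(\tau)\delta^{2j}$ equal to $\tau$ on the initial part; the $U_j$ with $j\ge1$ solve linear differential equations. On the final part all $U_j$ are affine. Truncating at $j<n$, we have there $U=(1+s(\delta))\tau+\sum T_j\delta^{2j}$.

In rescaled variables, \eqref{orbit} says that the second difference is the square of the first difference times a Lipschitz function. The truncation satisfies this up to $O(\delta^{2n+2})$. By Gronwall's inequality over $O(1/\delta)$ steps, it is $O(\delta^{2n})$-close to the true orbit.

Let $\Sigma$ be the action of the truncated solution and $\Delta'=(1+s)\Delta$. Up to the residual, $d\Sigma=S_0'(\Delta')\,d\phi_m-S_0'(\Delta)\,d\phi_0$. Increasing $\tau$ by $\delta$ shifts the indices, so
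\[
S_0(\Delta')-S_0(\Delta)=\Delta'S_0'(\Delta')-\Delta S_0'(\Delta)+O(\Delta^3\delta^{2n}).
\]
Since $(uS_0'-S_0)'\asymp u^2$, we get $s=O(\delta^{2n})$, that is, $s=0$. The same differential identity now shows that $\Sigma-mS_0(\Delta)$ is independent of $\tau$ and has $\Delta$-derivative $S_0'T'$, within the stated error. It is independent of $m$ and vanishes as $\Delta\to0$. This proves \eqref{delay}. For mirror images, reverse time.
\end{proof}

\subsection{Prescribing the delay}

\begin{lemma}\label{tune}
There is $c>0$ such that, for small $\ell$ and $\eps$, some polynomial $T_*$ has the following property. For $|\tau_0|,|\tau_1|\le c\eps^2$ there is a smooth function $W$ of zero mean, with $|W^{(k)}|\le C_k\eps\ell^{2-k}$, whose addition to $h_0$ on an interval of length $\ell$ in $Z$ creates a piece with delay
\[
T_*(\Delta)+\tau_0\ell+\tau_1\Delta^2/\ell .
\]
\end{lemma}

\begin{proof}
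We may assume $R_Z=1$. Take $W(x)=\mu\ell^2\omega(x/\ell)$, with $\omega\in C_c^\infty(0,1)$ of zero mean. The $T_j$ are smooth in $(\mu,\ell)$, up to $\ell=0$. Let $u(t)$ be the formal solution above, parametrized so that $\phi_i=u(t+i\Delta)$. Put
\[
\mathcal A=\frac1\Delta\int\Big[S\big(u(t),u(t+\Delta)\big)-S_0(\Delta)-S_0'(\Delta)\big(u(t+\Delta)-u(t)-\Delta\big)\Big]dt .
\]
Averaging \eqref{delay} over the initial point gives $\mathcal A=\int_0^\Delta S_0'T'-S_0'T$. So $\mathcal A'=-S_0''T$ as formal series. The functional is stationary at $u$. Its term linear in $\mu$ is therefore a multiple of $\int W=0$.

We compute the quadratic term at $\ell=0$, in rescaled variables. There the generating function is $a^3/3-2\mu a\,\omega(x)$, up to a telescoping term. Put $b=\delta/2$ and $u=t+\mu\psi+O(\mu^2)$. Let $\psi_\pm(t)=\frac12(\psi(t+b)\pm\psi(t-b))$. The coefficient of $\mu^2$ in $2b\mathcal A$ is the stationary value of $\int(b\psi_-^2-2\omega\psi_--2b\omega'\psi_+)$. By Fourier transform, this is the formal series
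\[
-\frac1{2\pi b}\int|\hat\omega(\xi)|^2(1-b\xi\cot b\xi)^2d\xi .
\]
Now $(1-x\cot x)^2=\sum_{k\ge2}c_kx^{2k}$ with all $c_k>0$, and $S_0''=b/2$. Hence
\[
T_j=\mu^2\Big(4^{-j}(j+1)c_{j+2}\|\omega^{(j+2)}\|_{L^2}^2+O(\ell+|\mu|)\Big).
\]
Use $n$ distinct dilates of $\omega$, with disjoint supports and amplitudes $\mu_i$. Their delays add. The matrix of leading coefficients is a Vandermonde matrix, up to diagonal factors. So $(T_j/\eps^2)_j$, as a function of $(\mu_i^2/\eps^2)_i\in[\frac12,2]^n$, is $C^1$-close to a fixed invertible linear map. Its image contains a ball of fixed radius.
\end{proof}

\subsection{Prescribing the action on a Cantor set}

\begin{lemma}\label{match}
Let $q\le Q$ be large, and let $L=Q^{C_*}$, where $C_*$ is a large absolute constant. Let $h_0+v$ be admissible, with $|v^{(k)}|\le Q^k$ for $k\le K$. Then $|D^KH_q|\lesssim L^K$.

Let $G$ be as in Lemma \ref{sep}, with $|D^KG_q|\lesssim L^K$ and $|G_q-H_q|\le\epsilon$, where $L^{-K/2}\le\epsilon\le L^{-30}$. Let $\mathcal C\subset\Lambda_q(G)$ have diameter at most $L^{-3}$. Let $\xi_1,\dots,\xi_K$ be vertices of its transits, at mutual distances at least $q^{-1/(2K)}$, inside an interval of $Z$ where $v=0$. Then there are functions $V_i$ with
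\[
|V_i^{(k)}|\lesssim q^3\epsilon L^{2k}\qquad(k\le K)
\]
such that, after adding $V_i$ to $h$ near $\xi_i$, the transit action has the same value and gradient as $G_q$ at every point of $\mathcal C$.
\end{lemma}

\begin{proof}
Put $\delta_k=2^{-k}L^{-2}$ and $M=\epsilon\delta_0^{-K}\ge L^{3K/2}$. Consider tuples $V=(V_i)$ of polynomials of degree $<K$, with $|V_i^{(k)}|\le q^3\epsilon\delta_0^{-k}$ within $O(\delta_0)$ of $\xi_i$. Let $H[V](z)$ and $\xi_i(z;V)$ be the resulting action and vertices, for $z$ within $\delta_0$ of $\mathcal C$. After a cutoff at scale $\delta_0$ these changes are admissible.

\emph{We claim that $|D^KH[V]|=o(M)$.} Repeated differentiation of a critical value expresses $D^KH[V]$ as a sum over trees with $K$ legs. A node of valence $k\ge3$ carries a $k$-th derivative of the action, an edge carries the inverse Hessian, and a leg carries the first $z$-derivative of the transit. The numbers $k-2$ add up to $K-2$.

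By (e), a node coming from $h_0+v$ contributes $O(L^{k-2})$, including its edges and legs. This proves the first assertion of the lemma. A node coming from $V$ contributes $O(q^3\epsilon\delta_0^{-\min(k,K-1)})$, since its legs are $O(1)$ by (c) and (d). So a tree consisting of one such node contributes $O(q^3M\delta_0)$. Any other tree with a $V$-node contributes $O(q^{13}M)$ times at least one factor $L\delta_0$ or $q^{13}\epsilon\delta_0^{-2}$. The claim follows.

Between the $\xi_i$ the orbit is an arithmetic progression with step $\Delta$. Area preservation and (a) give $|d\xi_i\wedge d\Delta|\asymp1/q$ in the coordinate $z$. Hence $|d\xi_i|\asymp1$ and $|d\xi_i\wedge d\xi_{i'}|\asymp|\xi_i-\xi_{i'}|$, and this persists for $\xi_i(\cdot\,;V)$. By Lagrange interpolation, every polynomial in $z$ of degree $<K$ is a sum of polynomials in the $K$ linear forms $d\xi_i$, with a loss $O(q^{1/2})$ in the coefficients.

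By Lemma \ref{sep}(ii), the chain components of $\mathcal C$ form nested partitions into clusters of diameter $\le\delta_k/2$, at mutual distances $\gtrsim\delta_k$. For $k=0$ there is one cluster. Choose a point in each cluster, and let $B$ be the ball of radius $\delta_k$ about it. We assign to each cluster a tuple $V$ such that
\begin{equation}\label{camp}
|G_q-H[V]|\le M\delta_k^K\quad\text{on }B .
\end{equation}
For $k=0$ take $V=0$. Let $B'\subset B$ be the ball of a subcluster. Let $\mathcal T$ be the Taylor polynomial of degree $K-1$ of $G_q-H[V]$ at its centre. By the claim, the remainder on $B'$ is $o(M\delta_k^K)$, and $|\mathcal T|\le2M\delta_k^K$ there. Write $\mathcal T=-2\sum_iU_i(l_i(z))\sin a_i$, where $l_i$ is the affine approximation of $\xi_i(\cdot\,;V)$ and $2a_i$ is the step at $\xi_i$, both taken at the centre. We can do so with
\begin{equation}\label{incr}
|U_i^{(s)}|\le q^2M\delta_k^{K-s}\quad\text{on }l_i(B').
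\end{equation}
By the first variation formula, on $B'$,
\[
H[V+U]=H[V]+\mathcal T+O(L\delta_k\,q^2M\delta_k^K)+O\big(q^{10}(q^2M\delta_k^{K-1})^2\big).
\]
Both errors are $o(M\delta_k^K)$. So $V+U$ satisfies \eqref{camp} on $B'$ with $k+1$ in place of $k$. By \eqref{incr}, the tuples stay in the class considered.

For each $z\in\mathcal C$ the tuples converge to a tuple $V_z$, and $G_q-H[V_z]$ vanishes to order $K$ at $z$. Suppose $z$ and $z'$ are first separated at stage $k$. By \eqref{incr}, the $s$-th derivatives of $V_z-V_{z'}$ are $O(q^2M\delta_k^{K-s})$ within $O(\delta_k)$ of their vertices. By Lemma \ref{sep}(i), $|\xi_i(z;V_z)-\xi_i(z';V_{z'})|\asymp\delta_k$. These are the hypotheses of Whitney's extension theorem for functions with bounded $K$-th derivative \cite[Ch.~VI]{St}. It gives functions $V_i$, with the stated bounds, that have the $(K-1)$-jet of $V_z$ at $\xi_i(z;V_z)$ for every $z$. The transit at $z$ for $V_z$ is then also the transit for these functions, with the same action and end momenta.
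\end{proof}

\section{Non-rigidity of Mather's $\beta$-function}\label{sec:main}

\subsection{Main results}

\begin{theorem}\label{main}
There are non-isometric strictly convex domains $\Omega^+$, $\Omega^-$ with
\[
\beta_{\Omega^+}(\rho)=\beta_{\Omega^-}(\rho)\qquad\forall\,\rho\in[0,\tfrac12]
\]
in each of the following classes.
\begin{itemize}
\item[{\bf (i)}] For any $\alpha\in(0,1)$: $C^{2,\alpha}$ domains of positive curvature, in any given $C^{2,\alpha}$-neighbourhood of the unit disk.
\item[{\bf (ii)}] For any $r<\infty$: $C^r$ domains whose curvature is positive except at one point.
\end{itemize}
\end{theorem}

This follows from the next theorem and the examples of Section \ref{sec:ex}.

\begin{theorem}\label{general}
Let $h_0$ be pinned and $r<\infty$. There are admissible tables $h^\pm=h_0+v^\pm$, with $\|v^\pm\|_{C^r}$ arbitrarily small and with the same $\beta$-function, such that $R^+(x)\not\equiv R^-(x)$ and $R^+(x)\not\equiv R^-(-x)$.
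\end{theorem}

\subsection{Proof of Theorem \ref{general}}
We may take $r$ to be an integer larger than any given absolute constant. Put $A=240(r+1)$ and $n=10A^4$, and then choose a large integer $M_0$. Define
\[
M_j=M_0^{A^j},\quad N_j=M_j^6,\quad \ell_j=M_j^{-3},\quad e_j=\ell_j^{2r+2},\quad w_j=e_j^{20}.
\]
Thus $\ell_j=N_j^{-1/2}$ and $w_j=M_{j+1}^{-1/2}$.

\subsubsection*{Step 1: the pieces}
In the half of $Z$ nearer to $0$, choose disjoint intervals $Z_j$ of length $\asymp2^{-j}$, with $Z_{j+1}$ nearer to $0$ than $Z_j$. In $Z_j$ choose four zones, with lengths and gaps $\asymp2^{-j}$. In order of distance from $0$, they receive a switch, a regulator, the correctors, and a second regulator. Call the third zone $Y_j$. The pieces of \emph{generation} $j$, each with a \emph{birth level}, are as follows.
\begin{itemize}
\item The \emph{switch} is born at $M_j$. Lemma \ref{tune}, with $\ell=\ell_j$ and $\eps=\ell_j^r$, gives $W$ and $\widetilde W$ with delays $T_*$ and $T_*+d_j$, for any $d_j\in(0,e_j]$. We add $W(x)+\widetilde W(-x)$ to $h^+$, and $\widetilde W(x)+W(-x)$ to $h^-$.
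\item The \emph{regulators}, for $j\ge2$, are born at $M_{j-2}$. They come from Lemma \ref{tune} with $\ell=\ell_{j-2}$ and $\eps=e_j^3$. Their delays are $T_*+t\Delta^2$ and $T_*-t\Delta^2$, for any $|t|\le e_j^6$. We add them and their mirror images to both tables.
\item The \emph{correctors} are born at $N_j$. They lie in $Y_j$, have length $\asymp w_j$, and have $C^r$ norm at most $w_{j+2}^3$. Each is added as $V(x)$ to $h^+$ and as $V(x-d_j)$ to $h^-$.
\end{itemize}
We first install switch $1$, then one arbitrary nonzero corrector of generation $1$. Then, for $j=2,3,\dots$, we install switch $j$, regulators $j$, and (if $j\ge3$) correctors $j-1$, in this order. We obey the following rule.

\smallskip
\noindent{\bf (R)} \emph{A piece born at $b$ is avoided by all minimizers of level $\le b+2$ in its table, with a margin comparable to its length. The only exception is that a corrector is met by the transits it is designed for.}
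\smallskip

Lemma \ref{thin} provides such positions for the switches, the regulators and the first corrector. The other correctors are placed in Step 4. By shadowing, regulators $j$ move the minimizers of level $\le N_j+2$ by $o(e_j^2)$. Everything installed after them has $C^1$ norm $O(w_j^3)$, and moves these minimizers by less than $w_j^2$. So the margins survive all later operations.

The sums converge in $C^r$, with norm tending to $0$ as $M_0\to\infty$. Switch $1$ gives $R^+(x)\not\equiv R^-(x)$. The first corrector gives $R^+(x)\not\equiv R^-(-x)$.

\subsubsection*{Step 2: exactly isospectral targets}
Let $h^\pm_{[q]}$ be $h_0$ plus the pieces of $h^\pm$ born at levels $\le q-2$. Let $H^\pm_{[q]}$ be its transit action for the letter $q$. Put $\iota(y,y')=(-y',-y)$. We claim that
\begin{align}
H^-_{[q]}&=H^+_{[q]}\circ\iota+O(q^{-n/3}) &&\text{if } M_j\le q\le N_j,\label{flip}\\
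H^-_{[q]}&=H^+_{[q]}+O(q^{-n/3}) &&\text{if } N_j\le q\le M_{j+1}.\label{ident}
\end{align}
We may compare $S$-actions instead. Indeed, the difference $\int_0^{2\pi}h+\int_y^{y'}h_0$ is $\iota$-invariant and is the same for both tables.

Call a piece \emph{transparent} if its length is $\gtrsim q^{-1/2}$. The long arc from $Z$ to $2\pi-Z$ is one. Consider an orbit with step $\asymp1/q$ that crosses a succession of transparent pieces. By Lemma \ref{cross}, its exit position, step and action depend only on the sum of the delays, up to $O(q^{3-n/2})$. The order, positions and orientations of the pieces do not matter. Adding a constant to a delay shifts the exit position, and changes neither step nor action.

For \eqref{flip}, reflect $h^+_{[q]}$. It then agrees with $h^-_{[q]}$ on the arc about $0$ that extends to $\pm Z_j$ inclusive. On the complementary arc both tables contain the same pieces, up to translations and reflections. All of these are transparent, because $q\ge w_{j-1}^{-2}$. Replacing one crossing of this arc by the other and shadowing gives \eqref{flip}.

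For \eqref{ident}, follow a transit of $h^+_{[q]}$. The tables agree until switch $j$, which is now transparent. After it, the orbit in $h^-_{[q]}$ is ahead by $d_j$. It therefore meets the translated correctors $j$ exactly as the first orbit meets the original ones. All other pieces before the second half of switch $j$ are transparent, with the same total delay in both tables. That second half removes the lead $d_j$, and after it the tables agree again. Shadowing gives \eqref{ident}.

For $q\le M_1$ the tables $h^\pm_{[q]}$ are equal and even, and we put $G_q^\pm=H^\pm_{[q]}$. For larger $q$ put $G_q^+=H^+_{[q]}$, except that
\[
G_q^+=\tfrac12\big(H^+_{[q]}+H^+_{[q]}\circ\iota\big)\quad\text{if $q$ is one of the $M_j$ or $N_j$.}
\]
Put $G_q^-=G_q^+\circ\iota$ in the ranges \eqref{flip}, and $G_q^-=G_q^+$ in the ranges \eqref{ident}. These definitions agree at the common endpoints, and
\begin{equation}\label{target}
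|G_q^\pm-H^\pm_{[q]}|\lesssim q^{-n/3}.
\end{equation}
For every $q$, the pair $(G^-_q,G^-_{q+1})$ is $(G^+_q,G^+_{q+1})$ or its composition with $\iota$. Composition with $\iota$ reverses words. Hence \emph{$G^+$ and $G^-$ have the same stationary average action at every rational level.}

The $G_q^\pm$ with $q\le M_j+1$ are known once regulators $j+1$ are in place, that is, before correctors $j$ are built. They involve only pieces of length at least $1/M_j$. Interpolating between \eqref{target} and the bound on $K$-th derivatives in Lemma \ref{match}, we see that \eqref{target} holds in $C^3$ with exponent $n/4$. The pieces not yet born at $q$ have $C^4$ norm $O(q^{-r})$. So $G^\pm$ satisfies the hypothesis of Lemma \ref{sep}, for the truncated tables as well as the current ones.

\subsubsection*{Step 3: isolated vertices}
Let $j\ge2$. In this step, translate all vertices of $h^-$ by $-d_j$. Call a vertex of a transit \emph{isolated} if every vertex within distance $\sqrt{w_j}$ of it, in any minimizer of level $\le N_j+2$ of either table, comes from the same table, the same letter, and the same index within the transit.

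\emph{We can choose $d_j$ and $t$ so that every transit with letter in $(M_{j-1},M_j]$ that occurs in a minimizer has $K$ isolated vertices in the middle half of $Y_j$, at mutual distances $\gtrsim2^{-j}$.}

First compare transits with the same letter $q$. In one table, vertices with different indices are $\gtrsim1/q$ apart, by the diameter bound in Lemma \ref{sep}. Now take different tables. By (R), the minimizers concerned do not depend on $d_j$. By Lemma \ref{thin}, the differences of their vertices are covered by $M_j^5$ intervals of length $e_j^2$. Choose $d_j$ at distance at least $e_j^2$ from these intervals. The regulators do not spoil this separation.

Next compare transits with different letters, in minimizers with levels in $[N_{j-2},N_j+2]$. Their steps $\Delta,\Delta'$ in $Y_j$ satisfy $|\Delta-\Delta'|\gtrsim N_j^{-2}$. In one table this follows from (d) and the diameter bound. It holds across the two tables because $\Delta_q^+-\Delta_q^-=o(q^{-2})$. Indeed, the pieces that are not transparent at $q$ have $C^4$ norm $O(q^{1-r/2})$, and the others have the same total delay in both tables.

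At these levels regulators $j$ are transparent. Take a minimizer for $t=0$, and shift by $t\Delta^2$ its parts between the two regulators, with the mirror operation on $-Z_j$. By Lemma \ref{cross} and shadowing, this gives the minimizer for the parameter $t$, up to an error below $w_j$. So two vertices with different letters move with relative speed $|\Delta^2-\Delta'^2|\gtrsim N_j^{-3}$. By Lemma \ref{thin}, at precision $w_j$ there are at most $N_j^5$ pairs to consider. The values of $t$ for which some pair comes within $2\sqrt{w_j}$ have measure $O(N_j^8e_j^{10})=o(e_j^6)$. Choose any other $t$.

Finally, the vertices of minimizers of level below $N_{j-2}$ are covered by $N_{j-2}^3$ intervals of length $w_j$. Each interval spoils at most one vertex of our transit. That transit has $\gtrsim2^{-j}M_{j-1}\gg N_{j-2}^3$ equally spaced vertices in $Y_j$. The assertion follows.

\subsubsection*{Step 4: the correctors}
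Let $M_{j-1}<q\le M_j$ and fix a sign. Split $\Lambda_q(G^\pm)$ into components $\mathcal C$ for chains with jumps $\le w_j$. By Lemma \ref{sep} they have diameter $O(w_j)$, and their images under any one vertex map $\xi$ are $\gtrsim w_j$ apart.

By (R), a transit with letter $m$ in a minimizer of level in $[M_{j-1},M_j+1]$ meets only pieces of $h^\pm_{[m]}$ and correctors of generation at least $j-1$. Those correctors have norm at most $w_{j+1}^3$. By \eqref{target} and shadowing,
\begin{equation}\label{close}
\text{these minimizers are within $w_{j+1}^2$ of the $G^\pm$-stationary sequences.}
\end{equation}
So Step 3 provides $K$ isolated vertices $\xi_i$ for each $\mathcal C$. Apply Lemma \ref{match} to $h^\pm_{[q]}$, with $Q=M_j$ and $\epsilon=M_{j-1}^{-n/4}$. Multiply $V_i$ by a cutoff that equals $1$ within $cw_j$ of $\xi_i(\mathcal C)$ and vanishes beyond distance $2cw_j$, for a small $c$. The result has $k$-th derivative $O(q^3\epsilon w_j^{-k})$ for $k\le K$. It therefore consists of pieces of length $\asymp w_j$. By the choice of $n$, its $C^r$ norm is at most $w_{j+2}^3$.

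Add it to the table $h^\pm$, and add its translate by $\pm d_j$ to the other table. By isolation and the separation of the components, all these pieces are disjoint and obey (R).

\subsubsection*{Step 5: conclusion}
Consider a word of level in $[M_{j-1},M_j]$, $j\ge2$, just after correctors $j$ are installed. Each of its letters has been corrected, in generation $j-1$ or $j$. Along its $G^\pm$-stationary sequence, take the corrected transits given by Lemma \ref{match}. By \eqref{close} and the margins in (R), they meet no pieces other than those used in that lemma. So they are transits of the current table, and their actions have the values and gradients of $G^\pm$. Their concatenation is therefore stationary. It is the minimizer, and it has the stationary action of $G^\pm$.

All later pieces avoid this minimizer, so it keeps its action in the limit. By Step 2, the two $\beta$-functions agree at this level.

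For levels in $[q_0,M_1]$, minimizers meet no piece except regulators $2$, which are common to both tables. For levels $\le q_0$ they avoid $\pm Z$, so a minimizer of either table has the same action in the other. Thus the $\beta$-functions agree at all rationals, and by continuity everywhere. \qed

\section{Examples of pinned tables}\label{sec:ex}

In both examples $x=0$ is a distinguished point of $h^\pm$: the only point where $R$ is not $C^1$. An isometry between the two tables must match these points, and so acts on normal directions by $x\mapsto\pm x$. Theorem \ref{general} excludes both possibilities. So Theorem \ref{main} follows once the examples are shown to be pinned.

\subsection{Half-orbits}
We will have $R=1$ near $\pi$, and $Z\subset[D,3D]$. A \emph{half-orbit} starts at $\phi_0=y$ and is followed until it passes $\pi$. Let $\Delta$ be its step near $\pi$, and let $\tau=i+(\pi-\phi_i)/\Delta$ be its arrival time. Let $g$ be the Jacobi field with $g_0=0$ and $g_1=a_0$. For $|y|\le\sigma_q$ and first step in $J_q$ we will check that
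\begin{equation}\label{half}
\begin{gathered}
a_0\asymp\sigma_q,\qquad R(x_i)a_i^3\asymp q^{-3},\qquad x_i\asymp(i+1)a_i,\qquad g_i\asymp ia_i,\\
g_{i+1}-g_i\asymp a_i\quad\text{near $\pi$, and on $Z$ where $v=0$.}
\end{gathered}
\end{equation}
The same then holds backwards from $2\pi+y'$, with arrival time $\tau'$. Transits with letter $m$ are the solutions of $\tau(y,\Delta)+\tau'(y',\Delta)=m$. We choose $J_q$ wide enough that a solution exists, with the margin required in (P1).

\begin{lemma}\label{halflemma}
If $D$ is small, \eqref{half} implies {\rm (P1)} and {\rm (P3)}, apart from the estimate of the left side in {\rm (P1)}.
\end{lemma}

\begin{proof}
Along $g$ the variations are $\dot\Delta\asymp1/q$ and $-\dot\tau\asymp q$. So $\Delta$ is a valid parameter and $-\partial_\Delta\tau\asymp q^2$. This gives uniqueness and nondegeneracy.

Let $f$ be the field obtained by varying $y/\sigma_q$ at fixed $\Delta$. The Wronskian $b_i(f_ig_{i+1}-f_{i+1}g_i)$ is constant, and is $\asymp q^{-3}$ at $i=0$. Near $\pi$ the field $f$ is constant. So $f\asymp1/q$ there, and $-\partial\tau/\partial(y/\sigma_q)\asymp1$. Also $f_i/g_i-f_{i+1}/g_{i+1}\asymp i^{-2}$. Hence $f_i\asymp a_i$, and $|f_{i+1}-f_i|\lesssim a_i/i$ on the parts of $Z$ where $v=0$.

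Now treat $m$ as a real parameter. The derivatives of $\Delta$ in $-m$, $-y/\sigma_q$ and $y'/\sigma_q$ are all $\asymp q^{-2}$. So varying $-m$ or $y'/\sigma_q$ moves the first half of the transit by a field $\asymp g/q$, while varying $y/\sigma_q$ moves it by $f+O(g/q)$. On $Z$ the index is $i\asymp Dq$, which gives (c) and (d). The field $g/q$ changes $p_0$ by $b_0a_0/q\asymp q^{-4}/\sigma_q$, which gives (b) and the mixed derivative in (a). The Green function is the product of the fields vanishing at the two ends, divided by their Wronskian. This gives (e).
\end{proof}

\subsection{Positive curvature: proof of Theorem \ref{main}(i)}
We may take $\alpha$ close to $1$. Let $F$ be convex on $[0,\infty)$ and smooth off $0$, with $F(y)=1-y^\alpha$ for $y\le\frac12$ and $F=0$ for $y\ge2$. Put
\[
R(x)=1+\eps F(|x|/t),\qquad t=\eps^{2-\alpha},\qquad q_0=\lceil B/t\rceil .
\]
On $[D,D+\eta]$ and its mirror image, make $R$ constant on the middle third, which is $Z$. This changes $R^{(k)}$ by $O(|R'(D)|\eta^{1-k})$. Close the curve by adding an even bump of size $O(\eps t)$ in $\frac52<|x|<3$.

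The parameters $1-\alpha$, $1/B$, $\eps$, $D$, $\eta$ and the admissibility threshold are chosen small, in this order. We write $o(1)$ for quantities that can be made small in this way, uniformly in $q$. Since $\eps t^{-\alpha}=\eps^{(1-\alpha)^2}$, we have $\|R-1\|_{C^\alpha}=o(1)$. By \eqref{orbit}, $|\log(p_{i+1}/p_i)|\lesssim\int_{\phi_i}^{\phi_{i+1}}|R'|$. So over one turn the steps vary by a factor $1+O(\eps)$.

\subsubsection*{Levels $\le q_0$}
Suppose a minimizer has a vertex with $|x_0|\le3D$, and put $a=a_0$. Then $t/B\lesssim a\le2$; the upper bound uses $a_0+a_1\le\pi$. Take the test field $\zeta_i=(1-|i|/N)_+$ with $N=C_B/\eps$. As $\int|R-1|\lesssim\eps t$, each turn changes $a_i$ by $O(\eps t)$. So $a_i=a(1+o(1))$ on the support of $\zeta$, and $\sum b_i(\zeta_{i+1}-\zeta_i)^2\lesssim a/N$.

By \eqref{hess}, $P_i$ is linear in $R-1$. The passage through $|x|\le2t$ contributes at most
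\[
\eps\Big(\int F(|x|/t)\,dx-\sum2\sin a_i\,F(|x_i|/t)\Big)+o(\eps a)\le-c_B\eps a .
\]
For $a\ge10t$, the term $i=0$ alone gives this inequality. For $a\le10t$, up to $o(a)$ we may take $x_i=2ai$ and $\sin a_i=a$. The sum is then a trapezoidal sum, which strictly exceeds the integral because $F$ is convex, and strictly so near $0$. The ratio $a/t$ ranges over a compact set, so $c_B>0$ is uniform.

The closing bumps and the other turns are reached only if $Na\gtrsim1$. They contribute at most $O(Na\,\eps t)=o(\eps a)$. For large $C_B$ the second variation is negative, a contradiction.

\subsubsection*{Levels $\ge q_0$}
Put $\Delta=2\pi/q$, $\sigma_q=\Delta/10$, $J_q=[\Delta/2,2\Delta]$, and
\[
\nu=R'/R,\qquad \kappa=\eps t^{-\alpha}\Delta^{\alpha-1}\ge\eps/t\gg1 .
\]
Integration by parts gives $P_i=-\int\sin(\theta-\phi_i)R\nu\,d\theta$, over the cell. By \eqref{orbit}, we may subtract any constant from $\nu$. Since $\int|x\nu'|\lesssim\eps$, a transit or half-orbit satisfies $\sum|\phi_i||P_i|\lesssim\eps\Delta^2$. Here the sum is over interior sites and $|\phi_i|$ is the distance to $2\pi\Z$.

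Summing the Jacobi equation twice now gives $g_{i+1}-g_i=a_0(1+O(\eps))$, and so \eqref{half}. It also shows that the Jacobi field along a transit with end values $1$ and $0$ is $(1-i/q)(1+O(\eps))$.

Consider a passage through $0$, with $\phi_0=\psi\Delta$ in the cell containing $0$. Thus $|\psi|\le\frac12+o(1)$. Before the flattening, the profile satisfies
\[
\int_{|x|<3\Delta}|\nu+\kappa\sgn x|=o(\kappa\Delta),\qquad \Delta\int_{|x|>\Delta}|\nu''|=o(\kappa),
\]
\[
\int_{|x|>\Delta}|\nu'|\lesssim\kappa,\qquad\int\nu^2\lesssim\eps\kappa .
\]
The flattening changes $\nu$ by a function whose $L^1$ distance from the functions constant on cells is $O(|R'(D)|\min(\eta,\Delta))=o(\kappa\Delta)$. It can be ignored in the two sums below, and so can $v$.

The central cell has $P_0=\kappa\Delta^2(\frac14-\psi^2+o(1))$. The other cells contribute $-\frac{\Delta^2}{12}\int_{|x|>\Delta}\nu'=-\frac16\kappa\Delta^2$, up to $o(\kappa\Delta^2)$. So over the passage
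\begin{equation}\label{stiff}
\sum P_i=\kappa\Delta^2\big(\tfrac1{12}-\psi^2+o(1)\big),\qquad\sum|P_i|\lesssim\kappa\Delta^2 .
\end{equation}

Expanding \eqref{orbit}, the increment of $\log(R(x_i)a_i^3)$ across a cell is
\[
\int_{-a_i}^{a_i}\tfrac12\big(3s^2/a_i^2-1\big)\nu(\phi_i+s)\,ds,
\]
with errors adding up to $O(\Delta\int\nu^2+\Delta^2)$. The kernel annihilates affine functions. So only the central cell matters, and the total increment over the passage is $\kappa\Delta(\psi-4\psi^3+o(1))$.

For a minimizer this increment is $O(\Delta)$. Indeed, two successive turns give interlacing arithmetic progressions on $[1,2]$, whose steps must differ by $O(\Delta^2)$. Hence $\psi=o(1)$ or $|\psi|=\frac12+o(1)$. Let $\zeta$ equal $1$ on $|x|\le1$ and decrease linearly to $0$ at $|x|=2$. Its second variation is $\sum P_i+O(\Delta^2)$. By \eqref{stiff} this is negative in the second case. So $\psi=o(1)$, which proves (P2).

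The left side in (P1) is the second variation of the field that equals $1$ at the junction, vanishes at the far ends, and is Jacobi along both transits. It equals the pairing of this field with $\zeta$. By \eqref{stiff}, which does not use the orbit equation at the junction, this is $\kappa\Delta^2(\frac1{12}-\psi^2+o(1))\asymp\kappa\Delta^2$. So (a) holds with $\lambda=\kappa$ and $c_0=(1-\alpha)/2$. The constant $C_0$ does not depend on $D$, and the table is pinned. \qed

\subsection{One flat point: proof of Theorem \ref{main}(ii)}
Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For odd $k$, define an even function $R$ by $R=1$ on $[D,\pi]$ and
\[
-xR'/R=(1-1/k)\,\chi\big(\eta\log(D/x)\big)\qquad(0<x\le D).
\]
Choose $D$ so that $\int_0^DR$ equals a fixed small number $\mu$. Close the curve with a bump as before, and put $Z=(2D,3D)$. Near $0$ we have $R=c|x|^{1/k-1}$, so $x$ is a multiple of the $k$-th power of arclength. The table is therefore $C^\infty$, with exactly one flat point.

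We choose $\eta$ small, then $q_0$ large, then $k$ large. Since $xR(x)$ increases,
\[
\Gamma(x):=\frac1{xR(x)}\int_0^xR\ \ge\ \min\big(ke^{-1/\eta},\mu/x\big)\quad(x\le1),\qquad D\le\mu e^{1/\eta}/k .
\]
So $\Gamma$ is as large as we like for $x\lesssim1/q_0$, and $D$ is as small as we like. The constants below do not depend on $k$ or $D$. The admissibility threshold is chosen last, so that $v$ does not affect them.

\subsubsection*{Levels $\le q_0$}
By \eqref{orbit}, $a_{i\pm1}^2\lesssim a_i$. So a minimizer has $\sin a_i\ge c(q_0)$ for all $i$. The arc $|x|\le3D$ has length at least $2\mu$ and total curvature $6D$. If it contained a vertex, moving that vertex a distance $\mu$ along the arc would increase the perimeter by at least $c'(q_0)\mu^2-O(\mu D)>0$. So it contains none.

\subsubsection*{Half-orbits}
Let the first step $s$ be small, and let $|y|/s$ be small. Rescale by $s$. For a bounded number of steps, \eqref{orbit} is close to a model equation, in which $R=x^{-\gamma}$ with $\gamma\in[0,1]$, $y=0$, and $\sin u$ is replaced by $u$. The model is invariant under dilations, so its field $g$ is proportional to $(\phi_i)$. In the model $p_i$ does not increase, which gives $(a_i/x_i)^2\lesssim1/x_i$. So $a_i/x_i$ falls below any given $\vartheta$ within a number of steps depending only on $\vartheta$.

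From there on, use Lazutkin's coordinate $X_i=\int_0^{\phi_i}R^{1/3}$, and put $u_i=X_{i+1}-X_i$. The functions $x^j(\log R)^{(j)}$, $1\le j\le5$, are bounded. So \eqref{orbit} becomes $u_i=u_{i-1}+E(X_i,u_{i-1})$, with
\[
|E|+|X\partial_XE|+|u\partial_uE|\lesssim u^3/X^2 .
\]
Since $\sum u_i^2/X_i^2\lesssim\vartheta$, the $u_i$ are constant up to a factor $1+O(\vartheta)$. So are the relative variations $\dot X_i/X_i$ and $\dot u_i/u_i$ along $g$, which start out nearly equal because $g$ starts as a dilation.

Thus $\Delta^3\asymp s^3R(s)$ and $\tau\asymp1/\Delta$. Define $s_q$ by $s_q^3R(s_q)=q^{-3}$. Then \eqref{half} holds with $J_q=[s_q/C,Cs_q]$, for a large $C$, and with $\sigma_q$ a sufficiently small fixed multiple of $s_q$.

\subsubsection*{Levels $\ge q_0$}
By \eqref{S} and \eqref{orbit}, deleting $\phi_i$ from an orbit raises the action by at most $2a_{i-1}^2\int_{x_{i-1}}^{x_i}R$. Inserting a new point at $x_j$ lowers it by $\gtrsim a_j^3$. In a minimizer, no such exchange can lower the action. By averaging over a period, some deletion costs $O(q^{-3})$. So all steps are $O(1/q)$.

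Let $[x_{-1},x_0)$ be the cell containing $0$, and suppose by symmetry that $X=|x_{-1}|\ge x_0$. Put $\Gamma=\Gamma(X)$. Equation \eqref{orbit} gives $|\phi_0|\lesssim X/\Gamma$, so $a_0\lesssim x_0+X/\Gamma$. Also
\[
\int_{x_0}^{CX}R\lesssim XR(X)\min\big(\log(CX/x_0),\Gamma\big).
\]
Hence $p_1\lesssim X^2R(X)$. As $p_1\gtrsim a_1^2R(x_1)$, we get $x_1\lesssim X$. So deleting $\phi_1$ costs at most a constant times
\[
X^3R(X)\big((x_0/X)^2\log(CX/x_0)+1/\Gamma\big).
\]
Inserting a point at $x_{-1}$ gains $\gtrsim X^3R(X)$. It follows that $x_0\asymp X$. Both sides are therefore half-orbits of the kind just studied, so $X\asymp s_q$ and $|\phi_0|\lesssim s_q/\Gamma$. This proves (P2).

By \eqref{hess} and the bound on $f_1$ in the proof of Lemma \ref{halflemma}, the left side in (P1) is
\[
\int_{x_{-1}}^{x_0}\cos(\theta-\phi_0)R\,d\theta+O\big(s_qR(s_q)\big)\asymp\Gamma(s_q)\,s_qR(s_q)
\]
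before rescaling. So (a) holds with $\lambda=q\,\Gamma(s_q)$ and $c_0=1$. The table is pinned. \qed

\subsection{Some open questions}
A $C^\infty$ table of positive curvature has invariant curves near the boundary \cite{La}, so it is not pinned. Our method does not reach that class.

\medskip
\noindent{\bf Question 1.} \emph{Does $\beta$ determine every $C^\infty$ table of positive curvature? If so, at which regularity does rigidity begin?}

\medskip
\noindent{\bf Question 2.} \emph{Does Theorem \ref{main}(ii) hold with $r=\infty$?} The finite smoothness comes from Lemma \ref{match}, which uses one vertex for each derivative.

\end{document}
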